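\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The infinitesimal Blaschke--Santal\'o inequality in $L_p$]{The sharp infinitesimal Blaschke--Santal\'o inequality for subspaces of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\|\cdot\|$ be the norm of a finite-dimensional subspace of $L_p$, $p\ge 6$. We prove that on even functions the constant $1$ in the Brascamp--Lieb variance inequality for $e^{-\|x\|^p/p}dx$ improves to the sharp value $1-\frac1p$, and that this remains true after multiplying the measure by any even log-concave density. This is the second-order condition for the homogeneous tuple to maximize a multimarginal Blaschke--Santal\'o functional with an arbitrary even log-concave reference measure. It implies the local $L_q$-Brunn--Minkowski inequality with the optimal exponent $q=-\frac{n}{p-1}$ for the unit balls of all $n$-dimensional subspaces of $L_p$. The logarithmic Brunn--Minkowski inequality is recovered as $p\to\infty$.
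\end{abstract}

\maketitle

\section{Introduction}

The functional Blaschke--Santal\'o inequality holds with an arbitrary even log-concave reference measure $m$. Indeed, by a theorem of Klartag \cite{Kl07},
\begin{equation}\label{BS2}
\int_{\R^n} e^{-V}dm\int_{\R^n} e^{-V^*}dm\le\Bigl(\int_{\R^n} e^{-|x|^2/2}dm\Bigr)^2
\end{equation}
for every even $V$. The infinitesimal form of (\ref{BS2}) is the inequality
\begin{equation}\label{CFM}
\Var_\nu f\le\frac12\int|\nabla f|^2d\nu,\qquad \nu=\frac1Z e^{-|x|^2/2}\cdot m,\quad f \text{ even},
\end{equation}
on which the Gaussian (B)-theorem of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM} rests. The purpose of this paper is to prove the $L_p$ counterpart of (\ref{CFM}). Throughout, a log-concave measure is a nonzero measure with a log-concave density, not necessarily of finite mass.

\begin{definition}
A norm on $\R^n$ is called an $L_p$-norm if
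$$
\|x\|^p=\int_{\mathbb S^{n-1}}|\la a,x\ra|^p\sigma(da)
$$
for a finite measure $\sigma$. We write $\Phi=\frac1p\|x\|^p$.
\end{definition}

These are exactly the norms of the $n$-dimensional subspaces of $L_p$. The support of $\sigma$ contains a basis, so for $p\ge2$ the matrix $D^2\Phi$ is positive definite outside of $n$ hyperplanes.

Given positive numbers $p_1,\dots,p_N$ with sum $p$, consider the cost function and the functional
\begin{equation}\label{BSF}
c(x_1,\dots,x_N)=\int\prod_{i=1}^N|\la a,x_i\ra|^{p_i}\sigma(da),
\qquad
\mathcal{BS}(V_1,\dots,V_N)=\prod_{i=1}^N\Bigl(\int e^{-V_i/p_i}dm\Bigr)^{p_i}.
\end{equation}
A tuple of even functions $\{V_i\}$ is {\bf admissible} if $\sum_i V_i(x_i)\ge c(x_1,\dots,x_N)$. The homogeneous tuple $\{p_i\Phi\}$ is admissible by the arithmetic-geometric mean inequality.

Extending a theorem of Kalantzopoulos and Saroglou \cite{KS}, Kolesnikov \cite{Kol} showed that $\{p_i\Phi\}$ maximizes $\mathcal{BS}$ if $p_i\ge1$, the norm is that of $\ell_p^n$, and $m$ is log-concave and {\bf unconditional}. His proof uses coordinate reflections. In view of (\ref{BS2}), one would like to assume only that $m$ is even. This is a much stronger assertion. By concentrating $m$ near a subspace one obtains arbitrary $L_p$-norms, and its infinitesimal version already implies the logarithmic Brunn--Minkowski inequality as $p\to\infty$.

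Our main result is this infinitesimal version, in every dimension and for every $p\ge6$.

\begin{theorem}\label{main}
Let $p\ge6$, let $\|\cdot\|$ be an $L_p$-norm on $\R^n$, and let $m$ be an even log-concave measure. Consider the probability measure $\nu=\frac1Ze^{-\Phi}\cdot m$. Then every even $f\in C^1(\R^n)\cap L^2(\nu)$ satisfies
\begin{equation}\label{SBL}
\Var_\nu f\le\Bigl(1-\frac1p\Bigr)\int\la(D^2\Phi)^{-1}\nabla f,\nabla f\ra\,d\nu .
\end{equation}
\end{theorem}

The Brascamp--Lieb inequality \cite{BL} gives (\ref{SBL}) with the constant $1$. The constant $1-\frac1p$ is optimal for every norm, since equality holds for $f=\Phi$ and the Lebesgue measure $m$. The geometric form of the theorem reads as follows.

\begin{corollary}\label{sets}
Let $K\subset\R^n$, $n\ge2$, be the unit ball of an $L_p$-norm, $p\ge6$, and let $\mu_K$ be the cone probability measure on $\partial K$. Then every even $0$-homogeneous $h\in C^1(\R^n\setminus\{0\})$ satisfies
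\begin{equation}\label{HBM}
(n-q)\Var_{\mu_K}h\le\int_{\partial K}\bigl\la\bigl(D^2\tfrac12\|x\|^2\bigr)^{-1}\nabla h,\nabla h\bigr\ra\,d\mu_K
\end{equation}
with $q=-\frac n{p-1}$. For the unit ball of $\ell_p^n$, equality is attained by a nonconstant $h$.
\end{corollary}

Inequality (\ref{HBM}) is the local $L_q$-Brunn--Minkowski inequality for $K$ (see \cite{KM}, \cite{Mil}, \cite{KLR1}). In spectral terms, $\ell_p^n$ minimizes the first nonzero even eigenvalue of the Hilbert--Brunn--Minkowski operator among the $n$-dimensional subspaces of $L_p$.

Let us compare these statements with the earlier work.

\begin{itemize}
\item Quadratic costs.

The Blaschke--Santal\'o inequality for the barycentric cost was proved by Nakamura and Tsuji \cite{NT} for functions and by Chen, Li, Xi and Xu \cite{CLXX} for sets. Rotem \cite{Rot} recently proved the set version of (\ref{BS2}).

\item The Lebesgue reference measure.

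Colesanti, Kolesnikov, Livshyts and Rotem \cite{CKLR} asked which $p$-homogeneous potentials maximize a weighted Blaschke--Santal\'o functional, and derived (\ref{SBL}) as a necessary condition. They proved both properties for the $\ell_r$-norms with $2\le r\le p$. The relation between (\ref{SBL}) and (\ref{HBM}) was studied in \cite{KLR1}. For bodies with pinched curvature, (\ref{HBM}) with negative $q$ was obtained by E.~Milman \cite{Mil}.

\item General log-concave reference measures.

Cordero-Erausquin and Rotem \cite{CR} extended (\ref{CFM}) to rotationally invariant potentials. To our knowledge, the Euclidean norms were the only ones for which (\ref{SBL}) was known for all $m$. Kolesnikov, Livshyts and Rotem \cite{KLR2} obtained related inequalities for a class of unconditional potentials, and raised the question of such spectral estimates for restrictions to convex bodies. Theorem \ref{main} gives the restricted estimate for their example $\frac1p\sum_j|x_j|^p$ when $p\ge6$.

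\item The logarithmic Brunn--Minkowski inequality.

A proof of this conjecture of B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ} was presented in the OpenAI preprint \cite{OAI}; see also \cite{Kol2} for a resulting variance inequality. It gives (\ref{HBM}) with $q=0$ for all symmetric bodies, whereas the exponent in Corollary \ref{sets} is negative and proportional to the dimension. Cordero-Erausquin, Livshyts and Rotem \cite{CLR} point out that improved Brascamp--Lieb inequalities valid for all even log-concave perturbations are stronger than the (B)-property and are not established in \cite{OAI}.
\end{itemize}

The proof uses the Hessian metric $g$ of the moment map of $\nu$, which is described in section 2. The use of the moment map, together with the test fields and the tensor estimate of Lemma \ref{tensor}, is the method of \cite{OAI}. We claim no novelty for this part, but prove what we need.

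There are two new ingredients. The first is a dimension-free pointwise lower bound for $g$ by a multiple of the variable and degenerate matrix $D^2\Phi$, proved in section 3. The second is an integration by parts formula, which trades a square remainder in the tensor estimate for the exact gain in (\ref{SBL}). It is proved in section 4, along with Theorem \ref{main} and a version for centered measures without symmetry. In section 5 we deduce Corollary \ref{sets} and show that the second variation of (\ref{BSF}) at $\{p_i\Phi\}$ is nonpositive.

We do not prove that this tuple is a global maximizer. For $4\le p<6$ we obtain a dimension-free constant smaller than $1$ (Remark \ref{small}), but the sharp inequality for $2<p<6$ remains open.

\section{The moment map}

We call a probability measure $\nu=e^{-V}dx$ on $\R^n$ {\bf regular} if its barycenter is the origin, $V\in C^\infty(\R^n)$, $|\nabla V|\in L^2(\nu)$, and $D^2V\ge\varepsilon I$ for some $\varepsilon>0$. Until the proof of Theorem \ref{main}, $\nu$ is a fixed regular measure, and integrals are taken with respect to $\nu$.

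We use the following known facts. Existence is due to Cordero-Erausquin and Klartag \cite{CK}. For the Hessian bound see \cite{Kl14}, \cite{Fat}, and for the regularity see \cite{CF}.

\begin{theorem}\label{moment}
There is a smooth convex function $\varphi$ on $\R^n$ such that $e^{-\varphi}dy$ is a probability measure and $\nabla\varphi$ is a diffeomorphism of $\R^n$ pushing it forward onto $\nu$. Moreover, $0<D^2\varphi\le\varepsilon^{-1}I$.
\end{theorem}

Set $u=\varphi^*$, $g=D^2u$, and $\tau=g^{-1}\le\varepsilon^{-1}I$. The change of variables formula reads
\begin{equation}\label{MA}
\log\det D^2u=\la x,\nabla u\ra-u-V.
\end{equation}
For a vector field $Y$ put $\delta Y=\la\nabla V,Y\ra-\operatorname{div}Y$. Then $\int f\,\delta Y=\int\la\nabla f,Y\ra$ if $f$ or $Y$ has compact support.

Differentiating (\ref{MA}), we get $\sum_{i,j}\tau^{ij}u_{ijk}=\sum_ix_iu_{ik}-V_k$. Since $\partial_k\tau=-\tau(\partial_kg)\tau$, this means that
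\begin{equation}\label{Stein}
\delta(\tau a)=\la a,x\ra,\qquad a\in\R^n.
\end{equation}
Define
$$
Af=\delta(\tau\nabla f)=\la x,\nabla f\ra-\tr(\tau D^2f),\qquad
\Gamma(f,h)=\la\tau\nabla f,\nabla h\ra,\qquad \Gamma(f)=\Gamma(f,f).
$$
Linear functions $s$ satisfy $As=s$, and we have the chain rule
$$
A\,F(f_1,\dots,f_r)=\sum_i \partial_iF\,Af_i-\sum_{i,j}\partial_{ij}F\,\Gamma(f_i,f_j).
$$
The operator $A$ is the nonnegative weighted Laplacian of $(\R^n,g,\nu)$. This manifold is complete because $g\ge\varepsilon I$. By Chernoff's theorem \cite{Ch}, all powers of $A$ are essentially self-adjoint on $C_c^\infty(\R^n)\subset L^2(\nu)$.

Our formulas are covariant under linear changes of variables, with $a$ and $\nabla f$ regarded as covectors. Thus a pointwise computation can be made in {\bf normalized coordinates}, in which $g=I$ at the given point. In such coordinates we write
$$
C_k=(u_{ijk})_{i,j}=-\partial_k\tau,\qquad C_f=\sum_kf_kC_k,
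$$
and use the Hilbert--Schmidt norm and inner product for matrices. The operator $A$ acts on vectors and matrices entrywise. The next lemma is well known (see \cite{Kol14}, \cite{Kl14}).

\begin{lemma}
In normalized coordinates,
\begin{equation}\label{Ag}
Ag=D^2V-I-\sum_kC_k^2,\qquad A\tau=I-D^2V-\sum_kC_k^2 .
\end{equation}
In addition, every smooth $f$ satisfies
\begin{equation}\label{Bochner}
A\Gamma(f)\le2\Gamma(f,Af)-\Gamma(f)-\tfrac12|C_f|^2.
\end{equation}
\end{lemma}

\begin{proof}
The first formula is (\ref{MA}) differentiated twice. The second follows from it, because $A(g^{-1})=-Ag-2\sum_kC_k^2$ at a point where $g=I$. Next,
\begin{equation}\label{commute}
\partial_iAf=Af_i+f_i+\la C_i,D^2f\ra .
\end{equation}
By the product rule, (\ref{Ag}) and (\ref{commute}),
\begin{align*}
A\Gamma(f)&=\la(A\tau)\nabla f,\nabla f\ra+2\sum_if_iAf_i-2|D^2f|^2+4\la C_f,D^2f\ra\\
&=2\Gamma(f,Af)-\Gamma(f)-\la D^2V\,\nabla f,\nabla f\ra-\tfrac12|C_f|^2-2\bigl|D^2f-\tfrac12C_f\bigr|^2 .\qedhere
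\end{align*}
\end{proof}

Fix an even $\zeta\in C_c^\infty(\R^n)$ with $0\le\zeta\le1$ and $\zeta=1$ on the unit ball, and put $\zeta_R(x)=\zeta(x/R)$.

\begin{lemma}\label{maxpr}
If $v\in L^1(\nu)$ is smooth and $Av+\gamma v\le0$ for a constant $\gamma>0$, then $v\le0$.
\end{lemma}

\begin{proof}
Take a smooth convex $\Theta$ vanishing on $(-\infty,0]$, with $0<\Theta'\le1$ on $(0,\infty)$. Then $A\Theta(v)\le-\gamma v\Theta'(v)$, so
$$
\gamma\int\zeta_R\,v\,\Theta'(v)\le-\int\Theta(v)A\zeta_R .
$$
Since $\tau$ is bounded, the functions $A\zeta_R$, $R\ge1$, are uniformly bounded. They tend to zero pointwise, and hence $\int v\Theta'(v)=0$.
\end{proof}

\section{A lower bound for the Hessian metric}

Fix nonzero vectors $a_1,\dots,a_L\in\R^n$ and a number $p\ge6$, and set
\begin{equation}\label{T}
T(x)=\sum_{l=1}^L|\la a_l,x\ra|^{p-2}a_l\otimes a_l .
\end{equation}
Thus $(p-1)T$ is the Hessian of $\frac1p\sum_l|\la a_l,x\ra|^p$.

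\begin{theorem}\label{Schwarz}
If $D^2V\ge(p-1)T$ on $\R^n$, then $T\le(p-3)g$ on $\R^n$.
\end{theorem}

The proof is by the maximum principle. For each $a=a_l$ put
$$
s=\la a,x\ra,\qquad t=\Gamma(s)=\la\tau a,a\ra .
$$
The weight $|s|^{p-2}$ cannot be used directly, because $A\log|s|=1+t/s^2$ is unbounded. We will modify it where $s^2$ is small compared with $t$. This requires a substitute for $t$ whose logarithm has a bounded gradient. It is provided by the last term of (\ref{Bochner}), which was used by Klartag and Kolesnikov \cite{KK} to prove concentration for the eigenvalues of optimal transportation maps.

\begin{lemma}\label{smooth}
There is a smooth, positive and bounded function $\lambda$ such that
$$
t\le\lambda,\qquad A\log\lambda=1+\log\frac t\lambda,\qquad \Gamma(\log\lambda)\le\frac23 .
$$
\end{lemma}

\begin{proof}
The law of $\nabla u$ under $\nu$ is the log-concave measure $e^{-\varphi}dy$, so $|\nabla u|\in L^2(\nu)$. Letting $R\to\infty$ in
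$$
\int\zeta_R\tr g=\int\la\nabla u,\zeta_R\nabla V-\nabla\zeta_R\ra,
$$
we see that $\tr g\in L^1(\nu)$. Since $|a|^2/\tr g\le t\le|a|^2/\varepsilon$, we have $\log t\in L^2(\nu)$. Define
$$
\omega=(1+A)^{-1}(1+\log t),\qquad\lambda=e^\omega .
$$
Then $\omega$ is smooth by elliptic regularity, $\Gamma(\omega)\in L^1(\nu)$, and $A\omega=1+\log(t/\lambda)$. Lemma \ref{maxpr} gives $\omega\le1+\log\sup t$.

In normalized coordinates, $\partial_kt=-\la C_ka,a\ra$ and $t=|a|^2$. Therefore
$$
\Gamma(t)\le t\sum_k|C_ka|^2,\qquad |\Gamma(\log t,\omega)|\le|C_\omega| .
$$
By (\ref{Ag}) we have $At\le t-\sum_k|C_ka|^2$, and so $A\log t=At/t+\Gamma(t)/t^2\le1$. Thus $(1+A)(\log t-\omega)\le0$, and Lemma \ref{maxpr} yields $t\le\lambda$.

Finally, $\Gamma(\omega,A\omega)=\Gamma(\omega,\log t)-\Gamma(\omega)$, so (\ref{Bochner}) implies
$$
A\Gamma(\omega)+3\Gamma(\omega)\le2|C_\omega|-\tfrac12|C_\omega|^2\le2 .
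$$
It remains to apply Lemma \ref{maxpr} to $\Gamma(\omega)-\frac23$.
\end{proof}

\begin{lemma}\label{weight}
There is a positive continuous function $w\ge\frac{|s|^{p-2}}{p-3}$ of at most polynomial growth with the following property. In a neighborhood of every point $x_0$ there is a smooth positive $\tilde w\le w$ such that $\tilde w(x_0)=w(x_0)$ and
\begin{equation}\label{sub}
\tilde w\,(1+A\log\tilde w)\le(p-1)|s|^{p-2}\quad\text{at }x_0.
\end{equation}
\end{lemma}

\begin{proof}
Put
$$
\kappa=\frac{p-2}2\ge2,\qquad X=\frac{s^2}\lambda,\qquad X_0=\frac1{p-4}\le\frac12,
$$
and define
$$
w_1=\frac{|s|^{p-2}}{p-3},\qquad w_0=\frac{\bigl(X_0\lambda e^{2(X-X_0)}\bigr)^\kappa}{p-3}.
$$
Let $w=w_0$ on $\{X<X_0\}$ and $w=w_1$ on $\{X\ge X_0\}$. We have $w_1=\varrho^\kappa w_0$, where
$$
\varrho=\frac{Xe^{-2X}}{X_0e^{-2X_0}} .
$$
On $[0,\frac12]$ the function $Xe^{-2X}$ increases and the function $(1+2X)e^{-2X}$ decreases. Since $\frac{X_0}{1+2X_0}=\frac1{2\kappa}$, it follows that
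\begin{equation}\label{rho}
\frac{2\kappa X}{1+2X}\le\varrho\le1\qquad\text{for }X\le X_0 .
\end{equation}
In particular, $w\ge w_1$ everywhere. Clearly $w$ is continuous and positive, and it has polynomial growth because $\lambda$ is bounded.

If $X(x_0)\ge X_0$, take $\tilde w=w_1$. At $x_0$ one has $t/s^2\le1/X\le p-4$, so
$$
1+A\log w_1=p-1+(p-2)\frac t{s^2}\le(p-1)(p-3).
$$
This is (\ref{sub}).

If $X(x_0)<X_0$, take $\tilde w=w_0$. Up to an additive constant, $\log w_0=\kappa F$, where $F=\omega+2X$ and $\omega=\log\lambda$. Write $r=t/\lambda$. The chain rule and Lemma \ref{smooth} give
$$
AF=(1-2X)(1+\log r)+4X-4r+\frac{8s}\lambda\Gamma(s,\omega)-2X\Gamma(\omega).
$$
We use the inequalities $1+\log r\le er-1$ and $|\frac s\lambda\Gamma(s,\omega)|\le\sqrt{rX\Gamma(\omega)}$. With $D=4-e+2eX\in(0,4]$, we obtain
\begin{align*}
AF&\le-1+6X-Dr+8\sqrt{rX\Gamma(\omega)}-2X\Gamma(\omega)\\
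&\le-1+6X+\Bigl(\frac{16}D-2\Bigr)X\Gamma(\omega)
\le-1+X\Bigl(\frac{14}3+\frac{32}{3D}\Bigr).
\end{align*}
The function $(1+2X)(\frac{14}3+\frac{32}{3D})$ is convex in $X$, because $\frac{1+2X}D=\frac1e(1+\frac{2e-4}D)$. It is less than $13$ at $X=0$ and equals $\frac{44}3$ at $X=\frac12$. Hence
\begin{equation}\label{AF}
AF\le-1+\frac{44}3\cdot\frac X{1+2X}\qquad\text{for }X\le\frac12 .
\end{equation}
By (\ref{rho}), (\ref{AF}), the Bernoulli inequality, and the bound $(y/\kappa)^\kappa\le e^{y/e}$,
$$
1+\kappa AF\le1+\kappa\Bigl(\frac{22\varrho}{3\kappa}-1\Bigr)\le\Bigl(\frac{22\varrho}{3\kappa}\Bigr)^\kappa\le e^{\frac{22}{3e}}\varrho^\kappa .
$$
Since $\frac{22}{3e}<2.7<\log15$ and $15\le(p-1)(p-3)$, the right-hand side is at most $(p-1)(p-3)w_1/w_0$. This proves (\ref{sub}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{Schwarz}]
Let $w_l$ be the weight of Lemma \ref{weight} for the vector $a_l$. Put
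$$
G=\sum_lw_l\,a_l\otimes a_l\ge\frac T{p-3},\qquad \Lambda(x)=\max_{v\ne0}\frac{\la G(x)v,v\ra}{\la g(x)v,v\ra}.
$$
It suffices to show that $\Lambda\le1$. Suppose that this fails. The function $\Lambda$ is continuous and positive, and it has polynomial growth because $\tau$ is bounded. Therefore, for every small $\eta>0$, the function $\log\Lambda-\eta|x|^2$ attains its maximum at a point $x_\eta$. Moreover, $\Lambda_\eta=\Lambda(x_\eta)\ge\Lambda_*>1$ with $\Lambda_*$ independent of $\eta$.

Pass to normalized coordinates at $x_\eta$ and choose a unit vector $v_0$ with $G(x_\eta)v_0=\Lambda_\eta v_0$. The vector field $v(x)=\tau(x)^{1/2}v_0$ satisfies $\la gv,v\ra=1$. The numbers
$$
\pi_l=\Lambda_\eta^{-1}w_l(x_\eta)\la a_l,v_0\ra^2
$$
add up to $1$. By concavity of the logarithm, near $x_\eta$ we have
$$
\log\Lambda\ge\log\la Gv,v\ra\ge\Psi:=\sum_{l:\,\pi_l>0}\pi_l\log\frac{\tilde w_l\la a_l,v\ra^2}{\pi_l},
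$$
with equality at $x_\eta$. At this point $Gv=\Lambda_\eta v$ and $G\le\Lambda_\eta I$, so
\begin{align*}
\sum_{l:\,\pi_l>0}\pi_lA\log\la a_l,v\ra^2
&\le\frac2{\Lambda_\eta}\Bigl(\la Gv,Av\ra+\sum_k\la G\partial_kv,\partial_kv\ra\Bigr)\\
&\le2\la v,Av\ra+2\sum_k|\partial_kv|^2=A|v|^2+4\sum_k|\partial_kv|^2 .
\end{align*}
Here $|v|^2=\la\tau v_0,v_0\ra$ and $\partial_kv(x_\eta)=-\frac12C_kv_0$. By (\ref{Ag}), the last expression equals $1-H$, where $H=\la D^2V(x_\eta)v_0,v_0\ra$. Now (\ref{sub}) and the hypothesis $D^2V\ge(p-1)T$ give
$$
A\Psi(x_\eta)\le\sum_l\pi_l(1+A\log\tilde w_l)-H
\le\frac{p-1}{\Lambda_\eta}\la Tv_0,v_0\ra-H\le-\Bigl(1-\frac1{\Lambda_*}\Bigr)H.
$$

Return to the original coordinates. The function $\Psi-\eta|x|^2$ has a local maximum at $x_\eta$, so $A\Psi\ge\eta A|x|^2$ there. Consequently,
$$
0<\Bigl(1-\frac1{\Lambda_*}\Bigr)H\le2\eta\bigl(\tr\tau(x_\eta)-|x_\eta|^2\bigr)\le2\eta\Bigl(\frac n\varepsilon-|x_\eta|^2\Bigr).
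$$
Thus the points $x_\eta$ stay in a fixed closed ball. On this ball $D^2V\ge\gamma g$ for some $\gamma>0$, whence $H\ge\gamma$. Letting $\eta\to0$, we reach a contradiction.
\end{proof}

\section{The variance inequality}

For a vector field $Y$ write $DY=(\partial_jY^i)_{i,j}$. From $\partial_j\delta Y=\delta(\partial_jY)+(D^2V\,Y)_j$ one gets the standard identity
\begin{equation}\label{Boch2}
\int\delta Y\,\delta Z=\int\bigl(\tr(DY\,DZ)+\la D^2V\,Y,Z\ra\bigr)
\end{equation}
for smooth compactly supported fields. We want to bound $\int\tr(DY)^2$ from below by $\int\la TY,Y\ra$ for sufficiently many fields $Y$. Given $\chi\in C_c^\infty(\R^n)$, set
$$
Y=\tau\nabla(A\chi-\chi),\qquad S=DY,\qquad E=\tau D^2\chi,\qquad W=E\tau,\qquad M=E^2\tau .
$$
In normalized coordinates both $E$ and $S=D^2\psi-C_\psi$, where $\psi=A\chi-\chi$, are symmetric. It follows that $M$ and $(S-E)^2\tau$ are symmetric and nonnegative in all linear coordinates. The matrix $W$ is symmetric as well.

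\begin{lemma}\label{tensor}
One has $\delta(Wa)=\la a,Y\ra$ for every $a\in\R^n$, and
\begin{equation}\label{tens}
\int\tr S^2\ge\int\bigl(\tr(D^2V\,M)+\tr(S-E)^2\bigr).
\end{equation}
Every function in $L^2(\nu)$ orthogonal to the affine functions is an $L^2$-limit of functions of the form $\delta Y=A(A-1)\chi$.
\end{lemma}

\begin{proof}
By (\ref{Stein}), $\delta(\tau\xi)=\la x,\xi\ra-\tr(\tau D\xi)$ for every smooth field $\xi$. Take $\xi=(D^2\chi)\tau e_i$. In normalized coordinates this gives
$$
\delta(We_i)=A\chi_i+\la C_i,D^2\chi\ra,
$$
which equals $Y^i$ by (\ref{commute}). This proves the first assertion.

Integrating by parts and applying (\ref{Boch2}), we obtain
\begin{equation}\label{first}
\int\tr(SE)=\sum_i\int\delta(We_i)\,\delta(Ee_i)
=\int\Bigl(\tr(D^2V\,M)+\sum_{i,j,k}\partial_kW_{ij}\,\partial_jE_{ki}\Bigr).
\end{equation}
To evaluate the integrands, choose normalized coordinates in which $D^2\chi=\operatorname{diag}(b_1,\dots,b_n)$ at the given point. Then
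\begin{gather*}
\partial_kW_{ij}=\chi_{ijk}-(b_i+b_j)u_{ijk},\qquad
\partial_jE_{ki}=\chi_{ijk}-b_iu_{ijk},\\
\partial_kM_{ij}=(b_i+b_j)\chi_{ijk}-(b_i^2+b_ib_j+b_j^2)u_{ijk}.
\end{gather*}
Put
$$
P_{ijk}=\tfrac12(b_i+b_j)u_{ijk},\qquad Q_{ijk}=\chi_{ijk}-P_{ijk}.
$$
After symmetrization in $i,j$, the triple sum in (\ref{first}) becomes $|Q|^2-\la P,Q\ra$.

Next, pair the first formula in (\ref{Ag}) with $M$ and use $\int M_{ij}Ag_{ij}=\int\Gamma(M_{ij},g_{ij})$. This yields
\begin{equation}\label{second}
\int\tr(D^2V\,M)=\int\Bigl(\tr E^2+\sum_{i,j,k}\bigl(b_i^2u_{ijk}^2+u_{ijk}\partial_kM_{ij}\bigr)\Bigr)
=\int\bigl(\tr E^2+2\la P,Q\ra\bigr).
\end{equation}
Combining (\ref{first}) and (\ref{second}), we get
$$
2\int\tr(SE)=\int\bigl(\tr(D^2V\,M)+\tr E^2+2|Q|^2\bigr),
$$
and (\ref{tens}) follows.

For the last assertion, let $F\in L^2(\nu)$ be orthogonal to all $A(A-1)\chi$. We must show that $F$ is affine. The space $C_c^\infty$ is a core for $A^2$, and hence for $A(A-1)$. So $F$ lies in the kernel of this self-adjoint operator, and there are $\chi_r\in C_c^\infty$ with $\chi_r\to F$ and $A(A-1)\chi_r\to0$ in $L^2(\nu)$. Two integrations by parts give
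$$
\int\tr(\tau D^2\chi)^2=\int\tr(WD^2\chi)=\int\la Y,\nabla\chi\ra=\int\chi\,A(A-1)\chi .
$$
Thus $D^2\chi_r\to0$ locally in $L^2$, and $D^2F=0$ in the sense of distributions.
\end{proof}

The next lemma shows how to use the remainder $\tr(S-E)^2$.

\begin{lemma}\label{ridge}
Let $p\ge4$, $a\neq0$ and $s=\la a,x\ra$. Then
$$
\int|s|^{p-2}\la a,Y\ra^2\le\int|s|^{p-2}\Bigl((p-1)\la Ma,a\ra+\frac1{p-3}\la(S-E)^2\tau a,a\ra\Bigr).
$$
\end{lemma}

\begin{proof}
Put $y=\la a,Y\ra$ and $J=\int|s|^{p-2}y^2$. Since $y=\delta(Wa)$ and $s=\delta(\tau a)$, we can integrate by parts in two ways:
$$
J=\int\bigl\la Wa,\nabla(|s|^{p-2}y)\bigr\ra,\qquad
J=\int\bigl\la\tau a,\nabla(|s|^{p-4}s\,y^2)\bigr\ra .
$$
Where $s\ne0$, put $\theta=y/s$. In normalized coordinates $\nabla y=Sa$, and the two integrands are $|s|^{p-2}J_1$ and $|s|^{p-2}J_2$, where
$$
J_1=\la Ea,Sa\ra+(p-2)\theta\la Ea,a\ra,\qquad
J_2=2\theta\la a,Sa\ra+(p-3)\theta^2|a|^2 .
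$$
With $d=Ea-\theta a$, expansion of the squares gives
\begin{align*}
2J_1-J_2&=(p-1)|Ea|^2+2\la d,(S-E)a\ra-(p-3)|d|^2\\
&\le(p-1)|Ea|^2+\frac{|(S-E)a|^2}{p-3}.
\end{align*}
Since $J=\int|s|^{p-2}(2J_1-J_2)$, the lemma follows.
\end{proof}

We can now prove the inequality for regular measures. No symmetry is needed here.

\begin{theorem}\label{regular}
Let $p\ge6$, let $T$ be given by (\ref{T}), and let $\nu=e^{-V}dx$ be regular with $D^2V\ge(p-1)T$. Then every $f\in C^1(\R^n)\cap L^2(\nu)$ satisfies
$$
\min_{\ell\ \mathrm{affine}}\int(f-\ell)^2d\nu\le\int\la(D^2V+T)^{-1}\nabla f,\nabla f\ra\,d\nu .
$$
If $V$ and $f$ are even, the left-hand side equals $\Var_\nu f$.
\end{theorem}

\begin{proof}
Sum the inequality of Lemma \ref{ridge} over $a=a_1,\dots,a_L$. Using the hypothesis $(p-1)T\le D^2V$, Theorem \ref{Schwarz}, and then (\ref{tens}), we get
\begin{align*}
\int\la TY,Y\ra&\le\int\Bigl((p-1)\tr(TM)+\frac1{p-3}\tr\bigl((S-E)^2\tau T\bigr)\Bigr)\\
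&\le\int\bigl(\tr(D^2V\,M)+\tr(S-E)^2\bigr)\le\int\tr S^2 .
\end{align*}
By (\ref{Boch2}), $\int(\delta Y)^2\ge\int\la(D^2V+T)Y,Y\ra$. Therefore
\begin{align*}
2\int f\,\delta Y-\int(\delta Y)^2
&\le\int\bigl(2\la\nabla f,Y\ra-\la(D^2V+T)Y,Y\ra\bigr)\\
&\le\int\la(D^2V+T)^{-1}\nabla f,\nabla f\ra .
\end{align*}
Let $\ell$ be the orthogonal projection of $f$ onto the affine functions. By Lemma \ref{tensor} we may let $\delta Y\to f-\ell$ in $L^2(\nu)$. The left-hand side then tends to $\int(f-\ell)^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $m=e^{-U}dx$, where $U\colon\R^n\to(-\infty,+\infty]$ is even, convex and lower semicontinuous. Let $\rho_j$ be an even smooth probability density supported in the ball of radius $j^{-2}$, and let $U_j$ be the convolution of $\rho_j$ with $\inf_y(U(y)+j|x-y|)$. The functions $U_j\ge U(0)$ are smooth, even, convex and Lipschitz, and they converge to $U$ pointwise.

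Approximate $\sigma$ weakly by finitely supported measures. The corresponding functions $\Phi_j$ converge to $\Phi$ locally in $C^2$, and $D^2\Phi_j=(p-1)T_j$ with $T_j$ of the form (\ref{T}). Since $|s|^{p-2}$ is convex, the Jensen inequality gives $D^2(\Phi_j*\rho_j)\ge D^2\Phi_j$.

Fix $\varepsilon>0$. After normalization, the potentials
$$
V_j=\Phi_j*\rho_j+U_j+\tfrac\varepsilon2|x|^2
$$
define even regular measures. They satisfy $D^2V_j\ge(p-1)T_j$ and $D^2V_j+T_j\ge\frac p{p-1}D^2\Phi_j+\varepsilon I$. Theorem \ref{regular} and dominated convergence show that
$$
\Var_{\nu_\varepsilon}f\le\int\Bigl\la\Bigl(\frac p{p-1}D^2\Phi+\varepsilon I\Bigr)^{-1}\nabla f,\nabla f\Bigr\ra d\nu_\varepsilon,
\qquad\nu_\varepsilon=\frac1{Z_\varepsilon}e^{-\varepsilon|x|^2/2}\cdot\nu,
$$
for every even $f\in C^1_c(\R^n)$. The inverse matrix here is bounded. Applying the inequality to $\zeta_Rf$ and letting $R\to\infty$, we extend it to all even $f\in C^1(\R^n)\cap L^2(\nu)$. Finally, drop the term $\varepsilon I$ and let $\varepsilon\to0$.
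\end{proof}

\begin{remark}\label{small}
For $4\le p\le6$, inequality (\ref{SBL}) holds with the constant $\frac{3(p-1)}{4p-6}<1$ in place of $1-\frac1p$.

Indeed, in Lemma \ref{weight} take $X_0=\frac12$ and replace the denominator $p-3$ by $3$. For $X\ge\frac12$ we have $1+A\log w_1\le3(p-1)$. For $X<\frac12$ we have $\varrho\ge\frac{4X}{1+2X}$, and (\ref{AF}) gives $1+\kappa AF\le(\frac{11}3\varrho)^\kappa\le3(p-1)\varrho^\kappa$, because $1\le\kappa\le2$. The proof of Theorem \ref{Schwarz} now yields $T\le3g$. Multiplying the inequality of Lemma \ref{ridge} by $\frac{p-3}3\le1$, we obtain Theorem \ref{regular} with the matrix $D^2V+\frac{p-3}3T$. The approximation step is unchanged.
\end{remark}

\section{Consequences for sets and for functionals}

\begin{proof}[Proof of Corollary \ref{sets}]
We may assume that $\int h\,d\mu_K=0$. Apply Theorem \ref{main} to $f=\Phi h$, with $m$ the Lebesgue measure. Put $G=D^2\frac12\|x\|^2$. We have $\la\nabla h,x\ra=0$, $D^2\Phi\,x=(p-1)\nabla\Phi$, and
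$$
D^2\Phi=\|x\|^{p-2}G+(p-2)\|x\|^{p-4}\,Gx\otimes Gx .
$$
Hence, almost everywhere,
$$
\la(D^2\Phi)^{-1}\nabla f,\nabla f\ra=\frac p{p-1}\Phi h^2+\frac\Phi p\,\mathcal E,
\qquad \mathcal E=\|x\|^2\la G^{-1}\nabla h,\nabla h\ra,
$$
and $\mathcal E$ is $0$-homogeneous. Under $\nu$, the point $x/\|x\|$ has the law $\mu_K$ and is independent of $\Phi$, which has the Gamma distribution with parameter $n/p$. Thus (\ref{SBL}) becomes
$$
\frac np\Bigl(\frac np+1\Bigr)\int h^2d\mu_K\le\frac np\int h^2d\mu_K+\frac{n(p-1)}{p^3}\int\mathcal E\,d\mu_K .
$$
This is (\ref{HBM}), since $n-q=\frac{np}{p-1}$. For the $\ell_p$-norm and $f=\frac1p(|x_1|^p-|x_2|^p)$, both sides of (\ref{SBL}) are equal to $2/p$.
\end{proof}

We now return to the functional (\ref{BSF}).

\begin{corollary}\label{variation}
Let $p=\sum_ip_i\ge6$ and let $m$ be even and log-concave. Suppose that the tuple
$$
V_{i,\varepsilon}=p_i\Bigl(\Phi+\varepsilon f_i+\frac{\varepsilon^2}2h_{i,\varepsilon}\Bigr),\qquad1\le i\le N,
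$$
is admissible for all small $|\varepsilon|$. Here $f_i\in C^1(\R^n)$ are even and bounded, and $h_{i,\varepsilon}(x)$ are bounded and continuous in $(\varepsilon,x)$. Then
$$
\log\mathcal{BS}(V_{1,\varepsilon},\dots,V_{N,\varepsilon})\le\log\mathcal{BS}(p_1\Phi,\dots,p_N\Phi)+o(\varepsilon^2).
$$
\end{corollary}

\begin{proof}
Put $B=\frac p{p-1}D^2\Phi$. If $\sum_ip_iy_i=0$, then
\begin{equation}\label{expand}
\sum_ip_i\Phi(x+\varepsilon y_i)-c(x+\varepsilon y_1,\dots,x+\varepsilon y_N)
=\frac{\varepsilon^2}2\sum_ip_i\la B(x)y_i,y_i\ra+o(\varepsilon^2).
\end{equation}
This follows from the Taylor formula under the integral with respect to $\sigma$. Dominated convergence applies because the integrand is $O(\varepsilon^2|\la a,x\ra|^{p-2})$ where $|\la a,x\ra|\ge2|\varepsilon|\max_i|y_i|$, and is $O(|\varepsilon|^p)$ elsewhere.

Admissibility at $x_1=\dots=x_N$ gives $\sum_ip_if_i=0$. We may therefore take $y_i=-B^{-1}\nabla f_i(x)$ in (\ref{expand}) for almost every $x$. Admissibility at the points $x+\varepsilon y_i$ then yields
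$$
\sum_ip_ih_{i,0}\ge\sum_ip_i\la B^{-1}\nabla f_i,\nabla f_i\ra .
$$
On the other hand, the increment of $\log\mathcal{BS}$ equals
$$
\frac{\varepsilon^2}2\sum_ip_i\Bigl(\Var_\nu f_i-\int h_{i,0}\,d\nu\Bigr)+o(\varepsilon^2).
$$
The sum is nonpositive by Theorem \ref{main}.
\end{proof}

\begin{remark}
Let us explain how Theorem \ref{main} contains the logarithmic Brunn--Minkowski inequality. Suppose that $a_1,\dots,a_L$ span $\R^n$, and for real $\beta_l$ put
$$
\Phi_r=\frac1p\sum_l|e^{-r\beta_l}\la a_l,x\ra|^p,\qquad f=\partial_r\Phi_r .
$$
By the Cauchy--Schwarz inequality, $(1-\frac1p)\la(D^2\Phi_r)^{-1}\nabla f,\nabla f\ra\le\partial_r^2\Phi_r$. So (\ref{SBL}) implies that $r\mapsto\int e^{-\Phi_r}dm$ is log-concave. Letting $p\to\infty$, we find that
$$
r\mapsto m\bigl(\{x:|\la a_l,x\ra|\le e^{r\beta_l},\ 1\le l\le L\}\bigr)
$$
is log-concave. Approximation by polytopes gives the inequality of \cite{OAI} for all symmetric convex bodies. This argument uses only a finite-dimensional space of test functions for each potential, while (\ref{SBL}) holds for all even functions.
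\end{remark}

\end{document}
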